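\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{sdef}{Definition}[section]
\newtheorem{sprop}[sdef]{Proposition}
\newtheorem{sthm}[sdef]{Theorem}
\newtheorem{slem}[sdef]{Lemma}
\newtheorem{scor}[sdef]{Corollary}
\newtheorem{sques}[sdef]{Question}
\renewcommand{\qedsymbol}{{\sf q.e.d.}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\BBB}{\mathbb{B}}
\newcommand{\CCC}{\mathbb{C}}
\newcommand{\LLL}{\mathbb{L}}
\newcommand{\MMM}{\mathbb{M}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\QQQ}{\mathbb{Q}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\All}{\mathsf{All}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\omom}{\omega^\omega}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\ran}{\mathrm{ran}}
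\newcommand{\rk}{\mathrm{rk}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\LARGE Separating forcing--algebras along scales}\\[0.5cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that in ZF+DC the {\sc Ramsey} property of all sets of reals does not imply their {\sc Baire} property, and that the {\sc Baire} property of all sets neither excludes mad families nor implies {\sc Laver} measurability. We also determine all implications between the sentences ``Every set of reals is $\PPP$--measurable'' for random, {\sc Cohen}, {\sc Laver}, {\sc Miller} and {\sc Sacks} forcing.
\end{abstract}

\section{Introduction}

Each of the classical forcing notions adding a real comes with a $\sigma$--algebra of measurable sets. Random forcing gives {\sc Lebesgue} measurability, {\sc Cohen} forcing the {\sc Baire} property, and {\sc Mathias} forcing the {\sc Ramsey} property. In {\sc Solovay}'s model every set of reals has all these properties \cite{S70,Ma77}, so one is led to ask which of them follow from which. For $\mathbf\Delta^1_2$-- and $\mathbf\Sigma^1_2$--sets, characterizations such as those of {\sc Brendle} and {\sc L\"owe} \cite{BL99} turn this into a question about the kinds of reals that exist over the models $\LL[a]$. For the class of all sets no such translation is available, and much less is known. {\sc Shelah} proved that the {\sc Baire} property of all sets does not imply their {\sc Lebesgue} measurability \cite{Sh84}, and that the converse fails as well \cite{Sh85} ({\it cf.}\ \cite{FS20} for a projective version). {\sc Laguzzi} \cite{La14} separated {\sc Silver} measurability from {\sc Miller} and {\sc Lebesgue} measurability. To our knowledge it has remained open whether the {\sc Ramsey} property of all sets implies their {\sc Baire} property, and whether the latter implies {\sc Laver} measurability.

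A closely related problem is to decide which of these properties rule out maximal almost disjoint (mad) families. The {\sc Ramsey} property does. This was shown by {\sc Schrittesser} and {\sc T\"ornquist} \cite{ST19} under a uniformization hypothesis, which {\sc He}, {\sc Luo} and {\sc Zhang} \cite{HLZ26} removed. {\sc Lebesgue} measurability does not, by a theorem of {\sc Horowitz} and {\sc Shelah} \cite{HS17}. Their argument covers $\omom$--bounding forcings and leaves out the {\sc Baire} property, which is known to rule out maximal independent families \cite{HLZ26}.

We answer these questions negatively. From an inaccessible cardinal we obtain a model of ZF+DC in which all sets are {\sc Ramsey}, while some set has neither the {\sc Baire} property nor is {\sc Lebesgue} measurable (Theorem \ref{Ramsey}). From ZFC alone we obtain a model of ZF+DC in which all sets have the {\sc Baire} property, while there are a $\Pi^1_1$ mad family and a $\Delta^1_3$--set which is not {\sc Laver} measurable (Theorem \ref{Baire}). Neither complexity can be lowered to the preceding class: there are no analytic mad families \cite{Ma77}, and the {\sc Baire} property of $\mathbf\Sigma^1_2$--sets implies their {\sc Laver} measurability \cite[section 8]{BL99}. We also show that {\sc Lebesgue} measurability of all sets does not imply {\sc Miller} measurability (Theorem \ref{Lebesgue}).

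The guiding idea for Theorem \ref{Baire} comes from \cite{BL99}. There the reals are cut into $\omega_1$ layers along a scale of $\LL[a]$. Every tree of the relevant kind is shown to meet all sufficiently late layers, so the union of the even layers is not measurable. In \cite{BL99} the scale is available because transcendence over $\LL[a]$ fails. We need a scale which survives in a model where \emph{all} sets have the {\sc Baire} property. We replace domination by a strong form of splitting, and show that $\LL$ contains a scale of this kind for {\sc Shelah}'s model. For the {\sc Ramsey} property and {\sc Lebesgue} measurability we force, over {\sc Solovay}'s model, a set which has countably many points in each small set.

Several other ideas are borrowed. Our proof that suitable conditions decide all statements about a real is a balance argument in the sense of {\sc Larson} and {\sc Zapletal} \cite{LZ20}. Keeping the points of a generic set unbounded in order to preserve {\sc Lebesgue} measurability goes back to \cite{Sh85,HS17}, and Theorem \ref{Lebesgue} is close to these papers. Mad families made of $\aleph_1$ closed pieces were introduced by {\sc Brendle} and {\sc Khomskii} \cite{BK13}. {\sc Brendle} and {\sc Raghavan} \cite{BR14} obtained them from club--splitting sequences, and Proposition \ref{mad} is a definable version of their result. Lemma \ref{sweethit} is modelled on a theorem of {\sc Baumgartner} and {\sc Dordal} \cite{BD85} about {\sc Hechler} forcing.

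Section \ref{Defs} fixes the notation and lists the facts we quote. Section \ref{General} develops generic scales, which are applied to the {\sc Ramsey} property in section \ref{Ramseysec} and to {\sc Lebesgue} measurability in section \ref{Lebesguesec}. Section \ref{Bairesec} treats the {\sc Baire} property and depends only on section \ref{Defs}. Section \ref{Summ} collects the results in a table and states the one implication we cannot decide.

\section{Main definitions and notation}\label{Defs}

We write $\BBB$, $\CCC$, $\RRR$, $\LLL$, $\MMM$ and $\SSS$ for random, {\sc Cohen}, {\sc Mathias}, {\sc Laver}, {\sc Miller} and {\sc Sacks} forcing. Elements of $2^\omega$, $\omom$ and $[\omega]^\omega$ are all called reals, and $[T]$ is the set of branches of a tree $T$.
\begin{enumerate}
\item A set is $\BBB$--{\it measurable} if it is {\sc Lebesgue} measurable, and $\CCC$--{\it measurable} if it has the {\sc Baire} property.
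\item A set $B\subseteq[\omega]^\omega$ is {\sc Ramsey} if there is an infinite $y\subseteq\omega$ such that $[y]^\omega$ is contained in $B$ or disjoint from $B$.
\item The conditions of $\SSS$ are the perfect subtrees of $2^{<\omega}$. Those of $\MMM$ are the {\it superperfect} trees, {\it i.e.}\ subtrees of $\omega^{<\omega}$ in which every node extends to a node with infinitely many immediate successors. Those of $\LLL$ are the trees in which every node from the stem on has infinitely many immediate successors. For these three forcings, $B$ is $\PPP$--{\it measurable} if every $T\in\PPP$ has a subtree $T'\in\PPP$ with $[T']\subseteq B$ or $[T']\cap B=\emptyset$.
\end{enumerate}
Let $\All(\RRR)$ be the sentence ``every subset of $[\omega]^\omega$ is {\sc Ramsey}''. For the other forcings, $\All(\PPP)$ is ``every set of reals is $\PPP$--measurable''. A {\it mad family} is an infinite maximal family of infinite subsets of $\omega$ with pairwise finite intersections.

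\begin{sprop}\label{diagram}
The following implications hold in ZF+DC:
\[
\begin{array}{ccccccc}
&&&&\All(\CCC)&&\All(\BBB)\\
&&&&\Downarrow&&\Downarrow\\
\All(\RRR)&\Longrightarrow&\All(\LLL)&\Longrightarrow&\All(\MMM)&\Longrightarrow&\All(\SSS)
\end{array}
\]
\end{sprop}

These are well known. By \cite[Lemma 2.1]{BL99} it suffices in each case to find one tree whose branches all lie inside or all lie outside a given set. The increasing sequences from an infinite set form a {\sc Laver} tree, and a measurable set of positive measure has a perfect subset. The remaining arrows are in \cite[Corollary 3.5]{BL99}.

In sections \ref{General} to \ref{Lebesguesec}, $\kappa$ is inaccessible in $\LL$, and $\WW$ is an extension of $\LL$ by the {\sc L\'evy} collapse $\Coll(\omega,{<}\kappa)$. We use the following facts from \cite{S70,Ma77}. Here $b$ is any real of $\WW$.
\begin{itemize}
\item[(W1)] $\kappa=\aleph_1^\WW$ is inaccessible in $\LL[b]$. Every real of $\WW$ lies in $\LL[b][h]$ for some $\lambda<\kappa$ and some $h\in\WW$ which is $\Coll(\omega,\lambda)$--generic over $\LL[b]$.
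\item[(W2)] A statement with parameters in $\LL[b]$ holds in $\WW$ iff $\Coll(\omega,{<}\kappa)$ forces it over $\LL[b]$.
\item[(W3)] In $\WW$, every set of reals definable from reals and ordinals is {\sc Lebesgue} measurable and, if it is a subset of $[\omega]^\omega$, {\sc Ramsey}.
\end{itemize}
By (W1), if $\QQQ\in\LL[b]$ has size less than $\kappa$ in $\LL[b]$, then each condition of $\QQQ$ belongs to a filter in $\WW$ which is generic over $\LL[b]$.

We also need three facts about generic reals ({\it cf.}\ \cite{Ma77,BJ95}). Every infinite subset of a {\sc Mathias} real over a model $M$ is a {\sc Mathias} real over $M$. If $x$ is such a real, then $M[x]$ has the {\sc Laver} {\it property} over $M$: whenever $\la H_n:n\in\omega\ra\in M$ is a sequence of finite sets and $f\in M[x]\cap\prod_nH_n$, there is $S\in M$ with $f(n)\in S(n)\subseteq H_n$ and $|S(n)|\le n+1$ for all $n$. Finally, if $x$ is random over $M$, then every function in $M[x]\cap\omom$ is bounded everywhere by one in $M$.

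\section{General Results}\label{General}

We first describe the kinds of smallness for which we can add a scale.

\begin{sdef}
A {\it tree class} is an arithmetical set $\JJ$ of subtrees of $2^{<\omega}$ (or of $\omega^{<\omega}$) which is closed under subtrees and contains the tree of initial segments of every point of $2^\omega$ (or of $\omom$, respectively).
\begin{enumerate}
\item A set is $\JJ$--{\it small} if it is covered by countably many sets $[T]$ with $T\in\JJ$.
\item A real $x$ is $\JJ$--{\it bounded over} a real $a$ if every tree in $\JJ\cap\LL[a,x]$ is contained in a tree in $\JJ\cap\LL[a]$.
\end{enumerate}
\end{sdef}

\begin{sthm}\label{generic}
Let $\JJ$ be a tree class. There is a generic extension of $\WW$ without new reals which contains a set of reals $A$ with the following properties:
\begin{enumerate}
\item Every {\sc Borel} set which is not $\JJ$--small meets both $A$ and its complement.
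\item For every set of reals $B\in\LL(\omom,A)$ there are a real $a$ and a set $B'$, definable in $\WW$ from reals and ordinals, such that
\[x\in B\iff x\in B'\]
for all $x$ which are $\JJ$--bounded over $a$.
\end{enumerate}
\end{sthm}

The extension satisfies ZFC, so its inner model $\LL(\omom,A)$ satisfies ZF+DC by the usual argument. The proof of the theorem takes up the rest of this section.

\begin{sdef}
In $\WW$, let $\AAA$ consist of the pairs $(s,\TT)$, where $s$ is a countable set of points of the underlying space and $\TT$ is a countable subset of $\JJ$. We put $(s',\TT')\le(s,\TT)$ iff
\[s'\supseteq s,\qquad \TT'\supseteq\TT,\qquad (s'\setminus s)\cap[T]=\emptyset\ \mbox{ for all }T\in\TT .\]
If $G$ is generic, $A$ is the union of the first coordinates of the conditions in $G$. Its canonical name is $\dot A$.
\end{sdef}

This relation is transitive, and the coordinatewise union of a decreasing $\omega$--sequence is a lower bound for it. Hence $\AAA$ adds no reals.

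The generic filter is generated by a decreasing sequence $\la(s_\alpha,\TT_\alpha):\alpha<\omega_1\ra$. The sets $\bigcup\{[T]:T\in\TT_\alpha\}$ form a scale of small sets covering the space, and $A$ has countably many points in each of its layers. We pass to $\LL(\omom,A)$ in order to discard the enumeration of the layers.

\begin{slem}\label{mutual}
Let $M$ be an inner model of ZFC, and let $k_0,k_1$ be mutually generic over $M$. If $T\in\JJ\cap M[k_0]$ and $y\in[T]\cap M[k_1]$, then $y\in[T']$ for some $T'\in\JJ\cap M$.
\end{slem}
\begin{proof}
Let $\dot y\in M$ be a name for $y$ in the forcing which adds $k_1$. As $k_1$ is generic over $M[k_0]$, some $r\in k_1$ forces over $M[k_0]$ that $\dot y\in[T]$. Put
\[T':=\{t:\exists r'\le r\ (r'\Vdash t\subseteq\dot y)\}.\]
The relation $r'\Vdash t\subseteq\dot y$ is the same in $M$ and in $M[k_0]$. Thus $T'\in M$ and $T'\subseteq T$, whence $T'\in\JJ$. Clearly $y\in[T']$.
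\end{proof}

Call a condition $a$--{\it complete} if it has the form $(s,\JJ\cap\LL[a])$ with $s\in\LL[a]$. Note that $\JJ\cap\LL[a]$ is countable in $\WW$, by (W1).

\begin{slem}\label{decide}
Let $p$ be $a$--complete, and let $x$ be $\JJ$--bounded over $a$. Then $p$ decides every statement $\varphi(\dot A)$ whose other parameters lie in $\LL[a,x]$.
\end{slem}
\begin{proof}
Write $p=(s,\JJ\cap\LL[a])$ and $M=\LL[a,x]$. Let $\psi_0(b)$ say that the real $b$ codes a condition below $p$ which forces $\varphi(\dot A)$, and let $\psi_1(b)$ say the same for $\neg\varphi(\dot A)$. Since $\AAA$ and $\dot A$ are definable in $\WW$, these are statements in $\WW$ with parameters from $M$.

Suppose $p$ does not decide $\varphi(\dot A)$. Then both $\psi_0$ and $\psi_1$ have witnesses in $\WW$. By (W1) and (W2), for $i<2$ there are $\lambda_i<\kappa$, a condition $r_i\in\Coll(\omega,\lambda_i)$ and a name $\dot b_i\in M$ such that, over $M$,
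\[r_i\Vdash\mbox{``$\Coll(\omega,{<}\kappa)$ forces $\psi_i(\dot b_i)$''}.\]
In $\WW$, choose mutually generic filters $k_0\ni r_0$ and $k_1\ni r_1$ over $M$. By (W2), the interpretations of $\dot b_0$ and $\dot b_1$ code conditions $q_i=(s_i,\TT_i)\le p$ such that $q_0\Vdash\varphi(\dot A)$ and $q_1\Vdash\neg\varphi(\dot A)$. All members of $s_i$ and of $\TT_i$ lie in $M[k_i]$.

We claim that no $y\in s_1\setminus s$ is a branch of a tree in $\TT_0$. Otherwise Lemma \ref{mutual} gives $T'\in\JJ\cap M$ with $y\in[T']$. As $x$ is $\JJ$--bounded over $a$, the tree $T'$ is contained in some $T''\in\JJ\cap\LL[a]$. Then $y\in(s_1\setminus s)\cap[T'']$, which contradicts $q_1\le p$. Symmetrically, no point of $s_0\setminus s$ is a branch of a tree in $\TT_1$.

Since $s\subseteq s_0\cap s_1$, it follows that $(s_0\cup s_1,\TT_0\cup\TT_1)$ extends both $q_0$ and $q_1$. This is impossible.
\end{proof}

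\begin{proof}[Proof of \ref{generic}]
Let $G$ be $\AAA$--generic over $\WW$.

(i) Let $E$ be a {\sc Borel} set which is not $\JJ$--small, and let $(s,\TT)$ be a condition. The set $s\cup\bigcup\{[T]:T\in\TT\}$ is $\JJ$--small, so there is $y\in E$ outside it. The extension $(s\cup\{y\},\TT)$ forces $y\in\dot A$. The extension obtained by adding the tree of initial segments of $y$ to $\TT$ forces $y\notin\dot A$. Now (i) follows by genericity.

(ii) There are a formula $\varphi$, a real $a_0$ and finitely many ordinals $\bar\alpha$ such that
\[B=\{x:\WW[G]\models\varphi(x,a_0,\bar\alpha,A)\}.\]
Given a condition $(s,\TT)$, let $a$ be a real coding $a_0$, $s$ and $\TT$. Then $(s,\JJ\cap\LL[a])$ is an $a$--complete extension of $(s,\TT)$. So by genericity there are a real $a$ with $a_0\in\LL[a]$ and an $a$--complete $p\in G$. Put
\[B':=\{x:p\Vdash\varphi(x,a_0,\bar\alpha,\dot A)\}.\]
As $p$ is coded by a real, $B'$ is definable in $\WW$ from reals and ordinals. If $x$ is $\JJ$--bounded over $a$, then $p$ decides $\varphi(x,a_0,\bar\alpha,\dot A)$ by Lemma \ref{decide}. Hence $x\in B$ iff $x\in B'$.
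\end{proof}

\section{The {\sc Ramsey} Property}\label{Ramseysec}

Our first application is the following.

\begin{sthm}\label{Ramsey}
If ZFC is consistent with an inaccessible cardinal, then ZF+DC is consistent with the conjunction of:
\begin{enumerate}
\item $\All(\RRR)$;
\item there is a set of reals which does not have the {\sc Baire} property and is not {\sc Lebesgue} measurable.
\end{enumerate}
\end{sthm}

Call a tree $T\subseteq2^{<\omega}$ {\it narrow} if there is $k$ such that
\[|T\cap2^n|\le(n+1)^k\quad\mbox{for all }n,\]
and let $\JJ$ be the tree class of narrow trees. If $T$ is narrow, then $[T]$ is closed and null, hence nowhere dense. So $\JJ$--small sets are both meager and null.

The exponent $k$ is allowed to vary so that the class can absorb the loss caused by the {\sc Laver} property.

\begin{slem}\label{narrow}
Every {\sc Mathias} real $x$ over $\LL[a]$ is $\JJ$--bounded over $a$.
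\end{slem}
\begin{proof}
Let $T\in\LL[a,x]$ be narrow with exponent $k$. Let $H_n$ be the set of subsets of $2^n$ of size at most $(n+1)^k$. Apply the {\sc Laver} property to the function $n\mapsto T\cap2^n$. We get $S\in\LL[a]$ with $T\cap2^n\in S(n)\subseteq H_n$ and $|S(n)|\le n+1$. Put
\[T':=\Big\{t\in2^{<\omega}:\forall n\le|t|\ \Big(t|n\in\bigcup S(n)\Big)\Big\}.\]
This is a tree in $\LL[a]$. It contains $T$ and is narrow with exponent $k+1$.
\end{proof}

\begin{proof}[Proof of \ref{Ramsey}]
Take $A$ from Theorem \ref{generic} for this $\JJ$. We show that $\LL(\omom,A)$ is as required.

If $A$ had the {\sc Baire} property, then $A$ or its complement would contain a non--meager {\sc Borel} set. If $A$ were measurable, then one of them would contain a {\sc Borel} set of positive measure. Such sets are not $\JJ$--small, so both are excluded by \ref{generic}(i). This proves (ii).

For (i), let $B\subseteq[\omega]^\omega$ belong to $\LL(\omom,A)$, and take $a$ and $B'$ from \ref{generic}(ii). Let $m\in\WW$ be a {\sc Mathias} real over $\LL[a]$. Every infinite subset of $m$ is {\sc Mathias} over $\LL[a]$, and therefore $\JJ$--bounded over $a$ by Lemma \ref{narrow}. Hence
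\[B\cap[m]^\omega=B'\cap[m]^\omega .\]
Identify $m$ with $\omega$ by its increasing enumeration and apply (W3) to $B'\cap[m]^\omega$. We obtain an infinite $y\subseteq m$ such that $[y]^\omega$ is contained in $B'$ or disjoint from it. The same then holds for $B$. As $y$ is a real, it belongs to $\LL(\omom,A)$.
\end{proof}

\section{{\sc Lebesgue} Measurability}\label{Lebesguesec}

For $\mathbf\Sigma^1_2$--sets, {\sc Lebesgue} measurability implies the {\sc Baire} property and hence {\sc Miller} measurability ({\it cf.}\ \cite{BJ95}). For arbitrary sets even the weaker conclusion fails.

\begin{sthm}\label{Lebesgue}
If ZFC is consistent with an inaccessible cardinal, then ZF+DC is consistent with the conjunction of:
\begin{enumerate}
\item $\All(\BBB)$;
\item there is a set $A\subseteq\omom$ such that every superperfect tree has a branch in $A$ and a branch outside $A$.
\end{enumerate}
\end{sthm}
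\begin{proof}
Let $\JJ$ be the class of finitely branching subtrees of $\omega^{<\omega}$, and take $A$ from Theorem \ref{generic}. Every $\JJ$--small set is eventually dominated by a single function, and the set of branches of a superperfect tree is not. So (ii) follows from \ref{generic}(i).

Let $x$ be random over $\LL[a]$ and let $T\in\JJ\cap\LL[a,x]$. The levels of $T$ are finite, so there is $g\in\LL[a]$ such that $t(n)\le g(n)$ for all $t\in T$ and $n<|t|$. The tree of all sequences bounded by $g$ belongs to $\JJ\cap\LL[a]$ and contains $T$. Hence $x$ is $\JJ$--bounded over $a$.

Now let $B\subseteq2^\omega$ belong to $\LL(\omom,A)$, and take $a$ and $B'$ from \ref{generic}(ii). By (W1), the reals which are not random over $\LL[a]$ form a {\sc Borel} null set. Outside this set $B$ agrees with $B'$, which is measurable by (W3). So $B$ differs from a {\sc Borel} set by a subset of a {\sc Borel} null set. The codes of these two sets are reals, so $B$ is measurable in $\LL(\omom,A)$.
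\end{proof}

\section{The {\sc Baire} Property}\label{Bairesec}

In this section no large cardinal is needed, and the scale is constructible.

\begin{sthm}\label{Baire}
If ZFC is consistent, then ZF+DC is consistent with the conjunction of:
\begin{enumerate}
\item $\All(\CCC)$;
\item there is a $\Delta^1_3$--set $A\subseteq\omom$ such that every {\sc Laver} tree has a branch in $A$ and a branch outside $A$;
\item there is a $\Pi^1_1$ mad family.
\end{enumerate}
\end{sthm}

The model is the one of {\sc Shelah}. If a forcing $\PPP$ is {\it sweet} in the sense of \cite[section 7]{Sh84}, it has a dense set $D$ carrying equivalence relations $E_n$, $n\in\omega$, with the following properties. (The definition contains further clauses, which we do not use.)
\begin{itemize}
\item[(a)] Each $E_n$ has countably many classes.
\item[(b)] Any two $E_n$--equivalent conditions have a common extension in their $E_n$--class.
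\item[(c)] If $p_n\mathrel{E_n}p$ for all $n$, then the $p_n$ have a common extension.
\end{itemize}

\begin{sthm}[{\sc Shelah} {\cite[section 7]{Sh84}}]\label{Shelah}
In $\LL$ there is a c.c.c.\ forcing which is the union of an increasing $\omega_1$--chain of sweet complete subforcings, and which forces that every set of reals definable from reals and ordinals has the {\sc Baire} property.
\end{sthm}

For the rest of this section we work in a generic extension of $\LL$ by this forcing. In particular ZFC holds and $\aleph_1^\LL=\aleph_1$. We say that $z$ {\it hits} $y$ if $z\cap y$ is infinite.

\begin{slem}\label{sweethit}
For every infinite $x\subseteq\omega$ there is $\gamma<\omega_1$ with the following property. If $z\in\LL$ hits every infinite subset of $\omega$ in $\LL_\gamma$, then $z$ hits $x$.
\end{slem}
\begin{proof}
By the countable chain condition, $x$ has a name $\dot x$ in one of the sweet subforcings. We may assume that every condition forces $\dot x$ to be an infinite subset of $\omega$. Argue in $\LL$ with this subforcing. For each class $e$ of any of the relations $E_n$, put
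\[Y_e:=\{k\in\omega:\mbox{no }p\in e\mbox{ forces }k\notin\dot x\}.\]
By (a) there are only countably many such sets, so they all belong to some $\LL_\gamma$ with $\gamma<\omega_1$.

Let $z$ hit every infinite subset of $\omega$ in $\LL_\gamma$, and suppose that some $p\in D$ forces $z\cap\dot x\subseteq l$, where $l\in\omega$. Let $e_n$ be the $E_n$--class of $p$, and write $Y_n$ for $Y_{e_n}$. Since $p\in e_n$, we have $z\cap Y_n\subseteq l$. So every $Y_n$ is finite.

By (b) and the definition of $Y_n$, there is $p_n\in e_n$ which forces $k\notin\dot x$ for all $k$ in the finite set
\[(Y_{n+1}\cup\{n\})\setminus Y_n .\]
By (c), the $p_n$ have a common extension $q$. Take any $k\notin Y_0$. Either $k\in Y_{n+1}\setminus Y_n$ for some $n$, or $k$ belongs to no $Y_n$ and in particular $k\notin Y_k$. In both cases $q$ forces $k\notin\dot x$. Thus $q$ forces $\dot x\subseteq Y_0$, although $Y_0$ is finite. This is a contradiction.
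\end{proof}

We can now define the scale.

\begin{sdef}
A function $c:\omega\to\omega$ is {\it rich on} $y\subseteq\omega$ if it takes every value infinitely often on $y$. For $\alpha<\omega_1$, let $c_\alpha$ be the $<_\LL$--least function which is rich on every infinite set of the form
\[y\qquad\mbox{or}\qquad y\cap c_\beta^{-1}(0),\]
where $\beta<\alpha$, and $y=\omega$ or $y$ is a subset of $\omega$ in $\LL_\alpha$.
\end{sdef}

At each step there are only countably many sets to consider, so $c_\alpha$ exists. The sequence $\la c_\alpha:\alpha<\omega_1\ra$ is $\Sigma_1$--definable over $\LL_{\omega_1}$. Hence the relation ``$w$ codes a countable ordinal $\alpha$ and $u$ codes $\la c_\beta:\beta\le\alpha\ra$'' is $\Sigma^1_2$.

\begin{slem}\label{scale}
For every infinite $x\subseteq\omega$ there is $\gamma<\omega_1$ such that, whenever $\gamma\le\alpha<\beta<\omega_1$, the function $c_\alpha$ is rich on $x$ and the function $c_\beta$ is rich on $x\cap c_\alpha^{-1}(0)$.
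\end{slem}
\begin{proof}
Take $\gamma$ from Lemma \ref{sweethit}, and let $v\in\omega$. If $y\in\LL_\gamma$ is an infinite subset of $\omega$, then $c_\alpha$ is rich on $y$. In particular $y\cap c_\alpha^{-1}(0)$ is infinite, and so $c_\beta$ is rich on it. Therefore the constructible sets $c_\alpha^{-1}(v)$ and $c_\alpha^{-1}(0)\cap c_\beta^{-1}(v)$ hit every such $y$. By the choice of $\gamma$ they hit $x$.
\end{proof}

So the scale cuts the reals into layers. For $x\in\omom$ with infinite range, put
\[\rk(x):=\min\{\alpha<\omega_1:c_\beta\mbox{ is rich on }\ran(x)\mbox{ whenever }\alpha\le\beta<\omega_1\}.\]
If the range of $x$ is finite, put $\rk(x):=0$.

\begin{sprop}\label{layers}
For every {\sc Laver} tree $T$ there is $\gamma<\omega_1$ such that, for each countable $\alpha\ge\gamma$, some branch of $T$ has rank $\alpha+1$.
\end{sprop}
\begin{proof}
For each node $t\in T$ extending the stem, let $X_t$ be the infinite set of all $n$ with $t^\frown\la n\ra\in T$. Choose one $\gamma$ which satisfies Lemma \ref{scale} for all these sets, and let $\alpha\ge\gamma$. Let $T'$ consist of the nodes of $T$ all of whose entries beyond the stem lie in $c_\alpha^{-1}(0)$. Then $T'$ is a {\sc Laver} tree in $\LL[T]$, and its successor sets are the sets $X_t\cap c_\alpha^{-1}(0)$.

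All $\mathbf\Sigma^1_2$--sets have the {\sc Baire} property, so there is a {\sc Cohen} real over $\LL[T]$ by {\sc Solovay}'s characterization \cite[Theorem 5.1]{BL99}. Above its stem, $T'$ is isomorphic to $\omega^{<\omega}$ in $\LL[T]$. Hence there is $x\in[T']$ which is generic over $\LL[T]$ for the forcing $(T',\supseteq)$.

Let $\alpha<\beta<\omega_1$ and $v,l\in\omega$. Since $c_\beta$ is rich on every successor set of $T'$, the nodes having an entry $n>l$ with $c_\beta(n)=v$ are dense in $T'$. This dense set belongs to $\LL[T]$, so $x$ meets it. Thus $\ran(x)$ is infinite and $c_\beta$ is rich on it. On the other hand, $c_\alpha$ vanishes on almost all of $\ran(x)$. Hence $\rk(x)=\alpha+1$.
\end{proof}

The same scale also carries a mad family.

\begin{sprop}\label{mad}
There is a $\Sigma^1_2$ mad family.
\end{sprop}
\begin{proof}
For $0<\alpha<\omega_1$, let $k\mapsto\beta(\alpha,k)$ be the $<_\LL$--least map from $\omega$ onto $\alpha$. By recursion on $\alpha<\omega_1$ we define a tree $T_\alpha$ and a relation $\prec_\alpha$ on $\omega$. A strictly increasing sequence $\la m_0,\dots,m_{j-1}\ra$ belongs to $T_\alpha$ iff the following hold:
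\begin{itemize}
\item[(1)] $c_\alpha(m_0)=0$ if $j>0$, and $c_\alpha(m_{i+1})=m_i+1$ whenever $i+1<j$;
\item[(2)] if $\alpha>0$ and $k\le i<i'<j$, then $m_i\not\prec_{\beta(\alpha,k)}m_{i'}$.
\end{itemize}
Put $m\prec_\alpha m'$ iff $m$ occurs before $m'$ in some member of $T_\alpha$.

By (1), every number is the last entry of at most one member of $T_\alpha$. It follows that $\prec_\alpha$ is a partial order in which the predecessors of each element are linearly ordered. It also follows that every infinite $\prec_\alpha$--chain is contained in the range of a branch of $T_\alpha$.

Let $\mathcal F_\alpha$ be the set of ranges of branches of $T_\alpha$, and put
\[\mathcal F:=\bigcup_{\alpha<\omega_1}\mathcal F_\alpha .\]
The sequence of the $T_\alpha$ is $\Sigma_1$--definable over $\LL_{\omega_1}$, so $\mathcal F$ is $\Sigma^1_2$. Since $c_0$ is rich on $\omega$, already $\mathcal F_0$ is infinite.

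\medskip
{\it $\mathcal F$ is almost disjoint.} Two members of $\mathcal F_\alpha$ which share an element agree below that element. So distinct members of $\mathcal F_\alpha$ have finite intersection. Next let $\beta=\beta(\alpha,k)<\alpha$, let $\{m_0<m_1<\dots\}\in\mathcal F_\alpha$, and let $y\in\mathcal F_\beta$. As $y$ is a $\prec_\beta$--chain, clause (2) shows that $y$ contains at most one $m_i$ with $i\ge k$.

\medskip
{\it $\mathcal F$ is maximal.} Suppose that an infinite set $x$ is almost disjoint from every member of $\mathcal F$. Then $x$ contains no infinite $\prec_\beta$--chain, for any $\beta$. Write
\[C_\beta(m):=\{m':m\prec_\beta m'\}.\]
Let $\mathcal Z_\alpha$ be the countable {\sc Boole}an algebra generated by the finite sets and the sets $C_\beta(m)$ with $\beta<\alpha$ and $m\in\omega$. By Lemma \ref{scale}, for each $\alpha$ there is $\gamma(\alpha)<\omega_1$ such that every $c_\delta$ with $\delta\ge\gamma(\alpha)$ is rich on all infinite sets $x\cap z$ with $z\in\mathcal Z_\alpha$. Fix a countable limit ordinal $\delta$ closed under $\alpha\mapsto\gamma(\alpha)$. As $\mathcal Z_\delta=\bigcup_{\alpha<\delta}\mathcal Z_\alpha$, we get
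\[(\star)\qquad c_\delta\mbox{ is rich on every infinite set }x\cap z\mbox{ with }z\in\mathcal Z_\delta .\]

Let $U$ be a non--principal ultrafilter containing $x$, and put
\[K_k:=\{m\in x:C_{\beta(\delta,k)}(m)\in U\}.\]
Any two elements of $K_k$ have a common upper bound in $\prec_{\beta(\delta,k)}$ and are therefore comparable. So $K_k$ is a chain contained in $x$, and hence finite.

We now choose numbers $m_j$ and sets $x_j\in U$ of the form $x\cap z$ with $z\in\mathcal Z_\delta$. Start with $x_0=x$. Given $x_j$, use $(\star)$ to pick
\[m_j\in x_j\setminus(K_0\cup\dots\cup K_j)\]
such that $c_\delta(m_j)=0$ if $j=0$, and $c_\delta(m_j)=m_{j-1}+1$ otherwise. Then put
\[x_{j+1}:=\{m\in x_j:m>m_j\}\setminus\bigcup_{k\le j}C_{\beta(\delta,k)}(m_j).\]
None of the finitely many sets removed belongs to $U$, so $x_{j+1}\in U$. It is again of the required form.

The sequence $\la m_j:j\in\omega\ra$ is increasing and satisfies (1) and (2) for $\delta$. Its range is thus a member of $\mathcal F_\delta$ contained in $x$. This contradicts the choice of $x$.
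\end{proof}

\begin{proof}[Proof of \ref{Baire}]
We show that the inner model $\LL(\omom)$ of our extension is as required. It satisfies ZF+DC, and (i) holds in it by Theorem \ref{Shelah}. Statements (ii) and (iii) are projective, so it suffices to check them in the extension.

For (ii), put
\[A:=\{x\in\omom:\rk(x)\mbox{ is even}\},\]
where limit ordinals count as even. By Proposition \ref{layers}, every {\sc Laver} tree has branches of both parities.

To compute the complexity of $A$, let $x$ have infinite range and let $w$ code a countable ordinal $\alpha$. Then $\rk(x)=\alpha$ iff both of the following hold:
\begin{itemize}
\item $c_\beta$ is rich on $\ran(x)$ for all countable $\beta\ge\alpha$;
\item for every $\gamma<\alpha$ there is $\beta\in[\gamma,\alpha)$ such that $c_\beta$ is not rich on $\ran(x)$.
\end{itemize}
The first condition is $\Pi^1_2$ in $x$ and $w$, and the second is $\Sigma^1_2$. Quantifying over codes of even and of odd ordinals, we see that both $A$ and its complement are $\Sigma^1_3$.

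Finally, {\sc T\"ornquist} \cite{T13} proved that there is a $\Pi^1_1$ mad family if there is a $\Sigma^1_2$ one. So (iii) follows from Proposition \ref{mad}.
\end{proof}

\section{Summary and Questions}\label{Summ}

The table records which of the sentences $\All(\PPP)$ hold in the three models. Its entries follow from the three theorems and Proposition \ref{diagram}, with one exception. That $\All(\BBB)$ fails in the last model is {\sc Shelah}'s theorem \cite{Sh84}, since $\aleph_1^\LL=\aleph_1$ there.

\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
Model & $\BBB$ & $\CCC$ & $\RRR$ & $\LLL$ & $\MMM$ & $\SSS$\\ \hline\hline
Theorem \ref{Ramsey} & no & no & yes & yes & yes & yes\\ \hline
Theorem \ref{Lebesgue} & yes & no & no & no & no & yes\\ \hline
Theorem \ref{Baire} & no & yes & no & no & yes & yes\\ \hline
\end{tabular}
\end{center}

Going through the pairs of columns, we obtain:

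\begin{scor}
Assume that ZFC is consistent with an inaccessible cardinal. Let $\PPP$ and $\QQQ$ be among $\BBB$, $\CCC$, $\RRR$, $\LLL$, $\MMM$, $\SSS$, with $(\PPP,\QQQ)\ne(\LLL,\RRR)$. Then ZF+DC proves $\All(\PPP)\Rightarrow\All(\QQQ)$ iff this implication follows from the arrows of Proposition \ref{diagram}.
\end{scor}

In particular, the implications $\Gamma(\BBB)\Rightarrow\Gamma(\MMM)$ and $\Gamma(\CCC)\Rightarrow\Gamma(\LLL)$, which hold when $\Gamma$ is the class of $\mathbf\Sigma^1_2$--sets, are lost for the class of all sets. The second already fails for $\Delta^1_3$--sets.

The inaccessible cardinal is necessary in Theorem \ref{Lebesgue} by \cite{Sh84}. We make no such claim for Theorem \ref{Ramsey}. One pair is not decided by our models:

\begin{sques}
Does $\All(\LLL)$ imply $\All(\RRR)$ in ZF+DC?
\end{sques}

The scale of section \ref{Bairesec} cannot be used for a negative answer, because by Proposition \ref{layers} it destroys {\sc Laver} measurability as well.

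\begin{thebibliography}{HLZ26}

\bibitem[BJ95]{BJ95} T.~Bartoszy\'nski and H.~Judah, {\it Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem[BD85]{BD85} J.~E.~Baumgartner and P.~Dordal, Adjoining dominating functions, {\it J. Symbolic Logic} 50 (1985).

\bibitem[BK13]{BK13} J.~Brendle and Y.~Khomskii, Mad families constructed from perfect almost disjoint families, {\it J. Symbolic Logic} 78 (2013).

\bibitem[BL99]{BL99} J.~Brendle and B.~L\"owe, Solovay--type characterizations for forcing--algebras, {\it J. Symbolic Logic} 64 (1999); arXiv:math/9703203.

\bibitem[BR14]{BR14} J.~Brendle and D.~Raghavan, Bounding, splitting, and almost disjointness, {\it Ann. Pure Appl. Logic} 165 (2014).

\bibitem[FS20]{FS20} S.~D.~Friedman and D.~Schrittesser, Projective measure without projective Baire, {\it Mem. Amer. Math. Soc.} 267 (2020); arXiv:1401.6808.

\bibitem[HLZ26]{HLZ26} J.~He, J.~Luo and S.~Zhang, Ramsey property and pathological sets: almost disjointness, independence and other maximal objects, arXiv:2604.26570.

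\bibitem[HS17]{HS17} H.~Horowitz and S.~Shelah, Madness and regularity properties, arXiv:1704.08327.

\bibitem[La14]{La14} G.~Laguzzi, On the separation of regularity properties of the reals, {\it Arch. Math. Logic} 53 (2014); arXiv:2004.11719.

\bibitem[LZ20]{LZ20} P.~B.~Larson and J.~Zapletal, {\it Geometric Set Theory}, Amer. Math. Soc., 2020.

\bibitem[Ma77]{Ma77} A.~R.~D.~Mathias, Happy families, {\it Ann. Math. Logic} 12 (1977), 59--111.

\bibitem[ST19]{ST19} D.~Schrittesser and A.~T\"ornquist, The Ramsey property implies no mad families, {\it Proc. Natl. Acad. Sci. USA} 116 (2019); arXiv:1904.05824.

\bibitem[Sh84]{Sh84} S.~Shelah, Can you take Solovay's inaccessible away?, {\it Israel J. Math.} 48 (1984), 1--47.

\bibitem[Sh85]{Sh85} S.~Shelah, On measure and category, {\it Israel J. Math.} 52 (1985), 110--114.

\bibitem[So70]{S70} R.~M.~Solovay, A model of set--theory in which every set of reals is Lebesgue measurable, {\it Ann. of Math.} 92 (1970), 1--56.

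\bibitem[T\"o13]{T13} A.~T\"ornquist, $\Sigma^1_2$ and $\Pi^1_1$ mad families, {\it J. Symbolic Logic} 78 (2013).

\end{thebibliography}

\end{document}
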